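\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}}

\begin{document}
\title[A dimension-free area gap in the ball]
{A dimension-free area gap for the equatorial disk in the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $k$-dimensional free boundary minimal submanifold of the
unit ball $B^n$, other than an equatorial disk $D^k$, has area greater than
$(1+\frac1{2000})|D^k|$. This gap has the best possible order in $k$ and $n$.
The same method gives an absolute volume gap for minimal submanifolds of
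spheres. For hypersurfaces and $n\le 7$ we identify the second least area with
the width $\omega_{n+1}(B^n)$. In $B^3$ it is attained by the critical catenoid
or by a genus zero surface with three boundary components.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $B^n$ be the closed unit ball of $\R^n$ and let $2\le k<n$. A
\emph{free boundary minimal submanifold} $\Sigma^k$ is a smooth, compact,
connected, immersed minimal submanifold of $B^n$ whose boundary lies in
$\partial B^n$ and whose outward conormal $\eta$ equals the position vector $x$.
We call $\Sigma$ \emph{flat} if it is an equatorial disk $D^k$. Brendle \cite{B}
showed that $|\Sigma|\ge|D^k|$, with equality only in the flat case; for $k=2$
the inequality is due to Fraser and Schoen \cite{FS}. Put
\[
\varepsilon(k,n)=\inf\{\,|\Sigma|-|D^k| : \Sigma^k\subset B^n \text{ is not flat}\,\}.
\]
Ketover \cite{K} proved that this number is positive for surfaces. The general
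case is the main result of \cite{BV}.

\begin{theorem}[Barbosa--Viana]\label{old}
For all $2\le k<n$ we have $\varepsilon(k,n)>0$.
\end{theorem}

Their proof is by compactness. It gives no value for $\varepsilon(k,n)$, and it
leaves open whether the relative gap disappears as the dimension or the
codimension grows. Our main result shows that it does not.

\begin{theorem}\label{main}
Let $\Sigma^k$ be a free boundary minimal submanifold of $B^n$ which is not
flat. Then
\[
|\Sigma|>\Big(1+\frac1{2000}\Big)|D^k|.
\]
\end{theorem}

The critical $k$-dimensional catenoid \cite{SSTZ} is the intersection of a ball
with a complete minimal hypersurface of density two at infinity. By
monotonicity its area is less than $2|D^k|$. Therefore
\[
\tfrac1{2000}\,|D^k|\le\varepsilon(k,n)<|D^k|\qquad\text{for all }2\le k<n,
\]
which determines $\varepsilon(k,n)$ up to an absolute factor.

Theorem \ref{old} is modelled on the volume gap for closed minimal submanifolds
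of spheres. Explicit constants for that gap go back to Cheng, Li and Yau
\cite{CLY}; see \cite{GL,WX} for recent work, and the preprint \cite{O} for the
sharp bound in codimension one. As far as we know, the relative gaps available
in arbitrary codimension all tend to zero with the dimension. Our method removes
this dependence too.

\begin{theorem}\label{sphere}
Let $M^m$, $m\ge2$, be a closed immersed minimal submanifold of $\Sp^N$ which is
not totally geodesic. Then $|M|>(1+\frac1{500})|\Sp^m|$. For all $m$ larger than
an absolute constant, $|M|>(1+\frac1{25})|\Sp^m|$.
\end{theorem}

The proofs replace Allard's theorem by an explicit estimate, Proposition
\ref{gauss}, in which neither $k$ nor $n$ appears. As in White's regularity
theorem \cite{W}, we work at the scale of the largest curvature and use Gaussian
areas. Instead of passing to a limit, we regard the Gaussian area as a function
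of its center. It is then a supersolution of the heat equation, and its source
term can be bounded below by the curvature. The ingredients are Huisken's
identity \cite{H}, the heat kernel comparison of \cite{CLY}, and Simons'
inequality. Brendle's vector fields bound the Gaussian area from above.

In codimension one we can also describe the optimal constant. Let
$\omega_p(B^n)$ denote the $p$-th min-max width of the ball.

\begin{theorem}\label{width}
Every free boundary minimal hypersurface $\Sigma\subset B^n$ which is not flat
satisfies
\[
|\Sigma|\ge\omega_{n+1}(B^n)>|D^{n-1}|.
\]
If $3\le n\le7$, the first inequality is an equality for some embedded $\Sigma$
of Morse index at most $n+1$, so that
$\varepsilon(n-1,n)=\omega_{n+1}(B^n)-|D^{n-1}|$. If $n=3$, this surface is
either the critical catenoid or a surface of index four and genus zero with
exactly three boundary components.
\end{theorem}

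The strategy is that of Marques and Neves \cite{MN}. The sweepout is a free
boundary version of the family in \cite{O}, which is obtained by applying
Lorentz boosts to the graph of a distance function. Ko and Shao \cite{KS} had
shown, with a different family, that $\omega_4(B^3)$ is larger than $\pi$ and at
most the area of the critical catenoid.

\begin{remark}
The constants in Theorems \ref{main} and \ref{sphere} are not sharp. In $B^3$
the critical catenoid is conjectured to have the second least area
\cite[Open Question 10]{Li}. We do not prove this conjecture. Theorem
\ref{width} reduces it to excluding one topological type, genus zero with three
boundary components, and we have not been able to exclude it.
\end{remark}

The bound on the number of boundary components comes from the next estimate. In
genus zero it improves the lower bound $(b-1)/3$ of \cite{ACS,Sa}.

\begin{proposition}\label{index}
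Let $\Sigma\subset B^3$ be an embedded free boundary minimal surface of genus
zero with $b\ge 2$ boundary components. Then its Morse index is at least $b+1$.
\end{proposition}

\section{Density and curvature estimates}

\noindent We write $A$ for the second fundamental form, $|A|$ for its
Hilbert--Schmidt norm, and $v^\top$, $v^\perp$ for the tangential and normal
parts of a vector. On a minimal submanifold of $\R^n$, Simons' inequality with
the constant of Li and Li \cite{LL} reads
$\frac12\Delta|A|^2\ge|\nabla A|^2-\frac32|A|^4$. In particular,
\begin{equation}\label{simons}
\Delta|A|^2\ge-3|A|^4,\qquad \Delta|A|\ge-\tfrac32|A|^3\ \text{ where }A\neq0.
\end{equation}

In the next three lemmas $\Sigma^k\subset B^n$ is a free boundary minimal
submanifold and $\Theta=|\Sigma|/|D^k|$. The first combines the vector fields of
\cite{B} with the extended monotonicity argument of \cite{EWW}.

\begin{lemma}\label{density}
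For all $y\in B^n$ and $r>0$ we have $|\Sigma\cap B_r(y)|\le\Theta|D^k|r^k$. If
$|y|=1$, the right hand side may be halved. In particular, $\Sigma$ is embedded
if $\Theta<2$.
\end{lemma}

\begin{proof}
Write $y=se$ with $|e|=1$ and $0\le s\le1$, and let $d_\lambda=|\lambda x-e|$.
For $0\le\lambda<1$ the field $d_\lambda^{-k}(\lambda x-e)$ is smooth on $B^n$.
Its divergence on $\Sigma$ is
$k\lambda\, d_\lambda^{-k-2}|(\lambda x-e)^\perp|^2\ge0$. Hence
\[
I(\lambda):=\int_{\partial\Sigma}\frac{\lambda-\langle x,e\rangle}{d_\lambda^{k}}\ge0.
\]
On $\partial B^n$ we have $d_\lambda^2=1-2\lambda\langle x,e\rangle+\lambda^2$
and $d_s=|x-y|$. So for $s<1$,
\[
\int_{\partial\Sigma}d_s^{2-k}
=|\partial\Sigma|-(k-2)\int_0^sI(\lambda)\,d\lambda\le|\partial\Sigma|=k|\Sigma|.
\]
By Fatou's lemma the left hand side is at most $k|\Sigma|$ for $s=1$ as well.
On $\partial B^n$ we also have
$0\le\langle x-y,x\rangle=d_s^2-s(s-\langle x,e\rangle)$, and this equals
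$d_1^2/2$ when $s=1$. It follows that
\[
\int_{\partial\Sigma}\frac{\langle x-y,x\rangle}{|x-y|^k}\le k|\Sigma|,
\]
with $k|\Sigma|/2$ on the right if $s=1$. Now apply the Divergence Theorem to
the Lipschitz field $(x-y)/\max\{r,|x-y|\}^k$. Its divergence is $kr^{-k}$ in
$B_r(y)$ and is nonnegative outside, which gives both area bounds. Letting
$r\to0$ at a point with two preimages gives $\Theta\ge2$.
\end{proof}

Curvature gaps like the following one are known; compare \cite{BPG}. What
matters here is that the bound grows linearly in $k$.

\begin{lemma}\label{large}
If $\Sigma$ is not flat, then $R:=\max_\Sigma|A|\ge\max\{2,k/2\}$.
\end{lemma}

\begin{proof}
The normal field $J=x^\perp$ vanishes on $\partial\Sigma$ and satisfies
\begin{equation}\label{J}
\nabla^\perp J=-A(x^\top,\cdot),\qquad
\Delta^\perp J=-\sum_{i,j}\langle A_{ij},J\rangle A_{ij}.
\end{equation}
Suppose $J\equiv0$. Then $A(x,\cdot)=0$, and differentiating gives
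$\nabla_xA=-A$ by the Codazzi equation. At a maximum point of $|A|^2$, in the
interior or on the boundary, we have $\nabla_x|A|^2\ge0$. Thus $A\equiv0$ and
$\Sigma$ is flat.

Hence $J\not\equiv0$. By \eqref{J},
$\int|\nabla|J||^2\le\int|\nabla^\perp J|^2\le R^2\int|J|^2$, so $R^2$ is at
least the first Dirichlet eigenvalue $\lambda_1$ of $\Sigma$. If $f$ vanishes on
$\partial\Sigma$, then
\[
k\int f^2=-2\int f\langle\nabla f,x\rangle\le2\|f\|_2\|\nabla f\|_2,
\]
so $\lambda_1\ge k^2/4$. The function $\varphi=1-|x|^2$ satisfies
$-\Delta\varphi=2k\ge2k\varphi$. Pairing with the first eigenfunction gives
$\lambda_1\ge2k\ge4$.
\end{proof}

\begin{lemma}\label{boundary}
On $\partial\Sigma$ we have $\frac12\partial_\eta|A|^2=-|A|^2-k|A(\eta,\eta)|^2$.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_{k-1}$ be an orthonormal frame of $\partial\Sigma$. Since $J=0$
on $\partial\Sigma$, \eqref{J} gives $A(e_i,\eta)=0$. Differentiate this along
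$e_j$, using $\nabla_{e_j}\eta=e_j$ and the Codazzi equation:
\[
(\nabla_\eta A)(e_i,e_j)=-A(e_i,e_j)+\delta_{ij}A(\eta,\eta).
\]
As $A$ is trace free, $(\nabla_\eta A)(\eta,\eta)=-kA(\eta,\eta)$. Take the
inner product with $A$.
\end{proof}

We turn to the lower bound for Gaussian areas. Let $M^k\subset\R^n$ be any
compact immersed minimal submanifold with smooth boundary. Set
\[
G_t(w)=(4\pi t)^{-k/2}e^{-|w|^2/4t},\qquad F(y,t)=\int_MG_t(x-y)\,dx.
\]
Let $X_s$ be Brownian motion on $M$ with generator $\Delta$, let $T$ be the time
at which it first hits $\partial M$, and let $q(y,t)=\mathbb P_y(T\le t)$.

\begin{proposition}\label{gauss}
Assume $|A|\le1$ on $M$. For every interior point $y$ and every $t>0$, with
$q=q(y,t)$,
\begin{equation}\label{gaussineq}
F(y,t)\ge1-q+\frac t2\Big(e^{-3t}|A|^2(y)-\frac23t-2q-7\sqrt q\Big).
\end{equation}
\end{proposition}

\begin{proof}
For $z\in M$ let $N_z$ be the orthogonal projection onto the normal space at
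$z$, and let $h_z(x)=|N_z(x-z)|^2$. Minimality gives
\[
(\partial_t-\Delta_z)G_t(x-z)=\frac{h_z(x)}{4t^2}\,G_t(x-z).
\]
So if $f\ge0$ is continuous, $\int_M f(x)G_t(x-z)\,dx$ is a nonnegative
supersolution of the heat equation in $(z,t)$. Its lower limit at interior
points, as $t\to0$, is at least $f$. By It\^o's formula and Fatou's lemma,
\begin{equation}\label{compare}
\int_Mf(x)G_t(x-z)\,dx\ge\E_z[f(X_t);T>t].
\end{equation}
For $f=1$ we keep the source term and obtain
\begin{equation}\label{duhamel}
F(y,t)\ge1-q+\int_0^t\E_y[S(X_s,t-s);T>s]\,ds,
\end{equation}
where, by \eqref{compare},
\begin{equation}\label{source}
S(z,u):=\frac1{4u^2}\int_Mh_z(x)G_u(x-z)\,dx\ge\frac1{4u^2}\,\E_z[h_z(X_u);T>u].
\end{equation}

To estimate $S$, fix an interior point $z$ and $u>0$. Write $h=h_z$, $N=N_z$ and
$p=q(z,u)$. Define the tilt $\tau(x)=\sum_i|Ne_i|^2$, where $e_i$ is an
orthonormal basis of $T_xM$. Then
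\begin{equation}\label{first}
\Delta h=2\tau,\qquad|\nabla h|^2\le4h\tau,\qquad|\nabla\tau|^2\le4\tau,
\end{equation}
the last because $\nabla_j\tau=2\sum_i\langle A_{ij},Ne_i\rangle$. We also have
$\tau=\sum_a|a^\top|^2$, where $a$ runs over an orthonormal basis of the normal
space at $z$. Bochner's formula for the harmonic functions $\langle x,a\rangle$
gives
\[
\Delta\tau=2\sum_{i,j}|NA_{ij}|^2-2\sum_{a,j}|A(a^\top,e_j)|^2.
\]
The last sum is at most $|A|^2\tau$. The projection of the normal space at $x$
to $T_zM$ has squared Hilbert--Schmidt norm $\tau$, so
$|NA_{ij}|^2\ge(1-\tau)|A_{ij}|^2$. Since $|A|\le1$, we conclude that
\begin{equation}\label{second}
2|A|^2-4\tau\le\Delta\tau\le2.
\end{equation}

Let $\tau_s$ and $h_s$ be the values of $\tau$ and $h$ at $X_{s\wedge T}$, where
$X_0=z$. Both vanish at $s=0$. By \eqref{first} and \eqref{second},
$\Delta\tau^2\le12\tau$ and $\Delta h^2\le12h\tau$. Hence
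\begin{equation}\label{moments}
\E\tau_s\le2s,\qquad(\E\tau_s^2)^{1/2}\le\sqrt{12}\,s,\qquad
(\E h_s^2)^{1/2}\le3\sqrt{12}\,s^2.
\end{equation}
For the last bound, integrate
$\frac d{ds}\E h_s^2\le12\sqrt{12}\,s\,(\E h_s^2)^{1/2}$.

By \eqref{simons}, $e^{3s}|A|^2(X_s)$ is a submartingale up to time $T$. Since
$|A|\le1$, this gives
\begin{equation}\label{persist}
\E_z[|A|^2(X_s);T>s]\ge e^{-3s}|A|^2(z)-q(z,s).
\end{equation}
For $s\le u$ the right hand side is at least $\mu:=e^{-3u}|A|^2(z)-p$. Now
\eqref{second} and \eqref{moments} give $\E\tau_s\ge2\mu s-4s^2$. By the
Cauchy--Schwarz inequality,
\[
\E[\tau_s;T>s]\ge2\mu s-4s^2-\sqrt{12p}\,s.
\]
We have $\E h_u=2\int_0^u\E[\tau_s;T>s]\,ds$. Using Cauchy--Schwarz and
\eqref{moments} once more,
\[
\E[h_u;T>u]\ge2\mu u^2-\tfrac83u^3-4\sqrt{12p}\,u^2.
\]
As $2\sqrt{12}<7$, \eqref{source} yields
\[
S(z,u)\ge\tfrac12\Big(e^{-3u}|A|^2(z)-\tfrac43u-q(z,u)-7\sqrt{q(z,u)}\Big).
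\]

Insert this in \eqref{duhamel} with $z=X_s$ and $u=t-s$. By \eqref{persist} at
the point $y$, the first term has expectation at least $e^{-3t}|A|^2(y)-q$ on
$\{T>s\}$. By the Markov property, $\E_y[q(X_s,t-s);T>s]\le q$. By
Cauchy--Schwarz, the corresponding expectation of the square root is at most
$\sqrt q$. Integrating in $s$ gives \eqref{gaussineq}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{sphere}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Theta=|\Sigma|/|D^k|$. Dilate $\Sigma$ by the factor $R$ of Lemma
\ref{large}. Then $\Sigma$ has free boundary in the ball of radius
$R\ge\max\{2,k/2\}$, and $\max_\Sigma|A|=1$. The bound of Lemma \ref{density} is
scale invariant. Integrating it over the level sets of $G_t$ gives
\begin{equation}\label{upper}
F(y,t)\le\Theta\qquad\text{for all }y\in\Sigma,\ t>0.
\end{equation}
Define $\sigma=(R^2-|x|^2)/2R$. It vanishes on $\partial\Sigma$, and
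\begin{equation}\label{sigma}
|\nabla\sigma|\le1,\qquad-2\le\Delta\sigma=-k/R<0.
\end{equation}

\begin{claim}\label{point}
There is a point $y\in\Sigma$ with $\sigma(y)\ge\frac13$ and $|A|^2(y)\ge0.52$.
\end{claim}

Let us first see that the claim implies the theorem. By \eqref{sigma},
$\Delta e^{-\alpha\sigma}\le(\alpha^2+2\alpha)e^{-\alpha\sigma}$ for $\alpha>0$.
So $\exp(-\alpha\sigma(X_s)-(\alpha^2+2\alpha)s)$ is a supermartingale up to
time $T$, and
\[
q(y,t)\le\exp\big(-\alpha/3+(\alpha^2+2\alpha)t\big).
\]
Take $t=1/400$ and $\alpha=66$. Then $q\le e^{-10.78}<2.5\cdot10^{-5}$ and
$\sqrt q<0.005$. The bracket in \eqref{gaussineq} is at least
\[
0.516-0.002-0.0001-0.035>0.47.
\]
By \eqref{upper} and Proposition \ref{gauss},
\[
\Theta\ge1-2.5\cdot10^{-5}+\frac{0.47}{800}>1+\frac1{2000}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim \ref{point}]
Let $j=|x^\perp|/R$. Then $j=0$ on $\partial\Sigma$, and
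$|\nabla j|\le|\nabla\sigma|$ by \eqref{J}. Moreover,
\[
|\nabla\sigma|^2=1-2\sigma/R-j^2\ge1-\sigma-j^2.
\]
Follow the flow of $\nabla\sigma/|\nabla\sigma|^2$ from $\partial\Sigma$. Along
each trajectory $j\le\sigma$, so $|\nabla\sigma|^2\ge\frac59$ as long as
$\sigma\le\frac13$. The flow therefore reaches the level $\sigma=\frac13$ and
sweeps out a closed collar $U$, on which $|\nabla\sigma|^2\ge\frac59$. Since
$\sigma$ is superharmonic, $\sigma\ge\frac13$ outside $U$. If $|A|$ attains its
maximum outside $U$, we are done.

Otherwise, let
\[
\psi=\tfrac3{16}\big(e^{4\sigma}-1-4\sigma\big).
\]
On $U$ we have $0\le\psi<0.274$ and
\[
\Delta\psi\ge3e^{4\sigma}\cdot\tfrac59-\tfrac32\big(e^{4\sigma}-1\big)>\tfrac32.
\]
Let $y$ maximize $|A|+\psi$ on $U$. The maximum is at least $1$, so
$|A|(y)>0.726$ and $|A|$ is smooth near $y$. By \eqref{simons},
$\Delta(|A|+\psi)>0$ at $y$, so $y$ is not interior to $U$. On $\partial\Sigma$
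we have $\partial_\eta\psi=0$, and $\partial_\eta|A|<0$ wherever $A\ne0$ by
Lemma \ref{boundary}. So $y\notin\partial\Sigma$. Hence $\sigma(y)=\frac13$, and
$|A|^2(y)>0.726^2>0.52$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
Let $C$ be the cone over $M$, of dimension $k=m+1$, and let $r=|x|$. By the
monotonicity formula, all density ratios of $C$, and hence all its Gaussian
areas, are at most $\Theta=|M|/|\Sp^m|$. Let $r_1$ be the maximum of the norm of
the second fundamental form of $M$ in $\Sp^N$. By \cite{LL},
$r_1^2\ge2m/3\ge4/3$.

We apply Proposition \ref{gauss} to $C\cap\{r_1\le r\le r_2\}$, where $|A|\le1$.
Given $\delta>0$, there is a point $y$ with $r(y)=r_1+\delta$ and
$|A|(y)=r_1/(r_1+\delta)$. Since $|\nabla r|=1$ and $\Delta r\ge0$, the process
$\exp(-\alpha r(X_s)-\alpha^2s)$ is a supermartingale. With $\alpha=\delta/2t$
we see that the inner boundary is reached by time $t$ with probability at most
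$e^{-\delta^2/4t}$. The probability of reaching the outer boundary by time $t$
tends to zero as $r_2\to\infty$, because $\Delta r^2=2k$. Thus, with
$q=e^{-\delta^2/4t}$,
\[
\Theta\ge1-q+\frac t2\Big(\frac{e^{-3t}r_1^2}{(r_1+\delta)^2}-\frac23t-2q-7\sqrt q\Big).
\]
For $\delta=0.8$ and $t=0.016$ we have $q=e^{-10}$, and the bracket is at least
\[
0.332-0.011-0.0001-0.048>0.27.
\]
So $\Theta>1.0021$. For $\delta=\sqrt{r_1}$ and $t=1/5$, the lower bound tends
to $1+\frac1{10}(e^{-3/5}-\frac2{15})>1.041$ as $r_1\to\infty$. Since
$r_1^2\ge2m/3$, this proves the second statement.
\end{proof}

\section{Proof of Theorem \ref{width}}

\noindent In this section $k=n-1$. The space of relative mod $2$ cycles in
$(B^n,\partial B^n)$ is doubly covered by the space of sets of finite perimeter.
Let $\bar\lambda$ be the mod $2$ cohomology class of this cover. A
\emph{$p$-sweepout} is a map $\Phi$ from a finite complex to the space of cycles
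which is continuous in the flat topology, has no concentration of mass, and
satisfies $\Phi^*\bar\lambda^p\ne0$. The width $\omega_p=\omega_p(B^n)$ is the
infimum of $\sup\mathbf M(\Phi)$ over all $p$-sweepouts. We use two known
results.

\begin{theorem}[Guang--Li--Wang--Zhou \cite{GLWZ}]\label{minmax}
Let $3\le n\le7$. Then $\omega_p=\sum m_j|\Sigma_j|$ for some positive integers
$m_j$ and disjoint embedded free boundary minimal hypersurfaces $\Sigma_j$ of
$B^n$ whose indices add up to at most $p$.
\end{theorem}

\begin{theorem}[Devyver \cite{D}, Tran \cite{T}]\label{four}
An embedded free boundary minimal surface in $B^3$ which is not flat has index
at least four. If the index is four, the surface has genus zero. If, in
addition, it is an annulus, then it is the critical catenoid.
\end{theorem}

\begin{claim}\label{sweep}
If $\Sigma\subset B^n$ is an embedded free boundary minimal hypersurface which
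is not flat, then $\omega_{n+1}\le|\Sigma|$.
\end{claim}

\begin{proof}[Proof of Theorem \ref{width}, assuming Claim \ref{sweep} and Proposition \ref{index}]
The claim, applied to the critical catenoid, gives $\omega_{n+1}<2|D^k|$. A
hypersurface which is not embedded has area at least $2|D^k|$ by Lemma
\ref{density}. So $|\Sigma|\ge\omega_{n+1}$ for every $\Sigma$ that is not flat.

Next consider the map
\[
E\longmapsto\int_E(1,x)\,dx-\int_{B^n\setminus E}(1,x)\,dx\in\R^{n+1}.
\]
It changes sign when $E$ is replaced by its complement. Since
$\Phi^*\bar\lambda^{n+1}\ne0$, every $(n+1)$-sweepout contains the boundary of a
set on which this map vanishes. Among sets of half the volume, the half-balls
are the only minimizers of relative perimeter \cite{BS}, and the map does not
vanish on them. By compactness and lower semicontinuity of perimeter,
$\omega_{n+1}>|D^k|$.

Let $n\le7$. Each $\Sigma_j$ in Theorem \ref{minmax} has area at least $|D^k|$.
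As $|D^k|<\omega_{n+1}<2|D^k|$, the width $\omega_{n+1}$ is the area of a single
hypersurface, which is not flat and has index at most $n+1$. If $n=3$, Theorem
\ref{four} shows that it has index four and genus zero. It is not a disk by
Nitsche's theorem \cite{N}. By Proposition \ref{index} it has two or three
boundary components, and with two it is the critical catenoid.
\end{proof}

\begin{proof}[Proof of Claim \ref{sweep}]
Let $\widetilde\Sigma=\Sigma\cup\{\lambda x:x\in\partial\Sigma,\ \lambda\ge1\}$.
This is a properly embedded $C^1$ hypersurface of $\R^n$. Let $u$ be its signed
distance function, $\nu$ the unit normal pointing into $\{u>0\}$, and $S=-d\nu$
the shape operator of $\Sigma$.

We have $\int_{\partial\Sigma}x=0$, and $\partial\Sigma$ lies in no hyperplane
through the origin because $\Sigma$ is not flat. So every direction makes a
uniformly acute angle with some point of $\partial\Sigma$. Hence
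$|u(y)|\le\theta|y|+1$ for some $\theta<1$. With $C=2/(1-\theta)$ it follows that
\begin{equation}\label{slab}
|u(y)|<|t|\qquad\text{whenever }|y|^2-t^2<1\text{ and }|t|>C.
\end{equation}

Give $\R^n\times\R$ the Lorentz metric $|dy|^2-dt^2$. For $|a|<1$ and $|s|<1$
let $\gamma=(1-|a|^2)^{-1/2}$ and $c=(1-s^2)^{1/2}$. Let $\Lambda_a$ be the
boost with $\Lambda_a(0,1)=\gamma(a,1)$. To each $\xi$ in the open unit ball we
associate the point
\[
(y,t)=c^{-1}\Lambda_a(\xi,s).
\]
Then $|y|^2-t^2<1$ and $t=\gamma(s+\langle a,\xi\rangle)/c$. The map
$\xi\mapsto(y,t)$ is a homothety of ratio $1/c$ into the spacelike hyperplane
$\{t=\langle a,y\rangle+\ell\}$, where $\ell=s/(c\gamma)$. Define
\[
E_{a,s}=\{\xi:u(y)<t\},\qquad Z_{a,s}=\{\xi:u(y)=t\}.
\]

\emph{The area bound.} Let $\xi\in Z_{a,s}$, and let $x$ be a point of
$\widetilde\Sigma$ nearest to $y$. Then $y=x+t\nu(x)$. If $|x|\ge1$, then
$\langle x,\nu\rangle=0$ and $|y|^2-t^2=|x|^2\ge1$, which is impossible. So $x$
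is an interior point of $\Sigma$. Because it is a nearest point, $I-tS\ge0$ at
$x$. The equation of the hyperplane gives
\[
t=\beta(x):=\frac{\ell+\langle a,x\rangle}{1-\langle a,\nu(x)\rangle}.
\]
The map $x\mapsto(x+\beta\nu,\beta)$ pulls the Lorentz metric back to
$|(I-\beta S)\,dx|^2$, since the terms in $d\beta$ cancel. Its Jacobian is thus
$|\det(I-\beta S)|$. At nearest points this is at most $1$, by
$\operatorname{tr}S=0$ and the inequality between the arithmetic and geometric
means. The area formula gives
\begin{equation}\label{area}
\mathcal H^k(Z_{a,s})\le c^k|\Sigma|.
\end{equation}

\emph{The sweepout.} By \eqref{area}, $E_{a,s}$ has relative perimeter at most
$|\Sigma|$ and depends continuously on $(a,s)$ in $L^1$. By \eqref{slab}, it
agrees with $\{s+\langle a,\xi\rangle>0\}$ outside the set
$\{|s+\langle a,\xi\rangle|\le Cc/\gamma\}$. Now $c/\gamma$ tends to zero at the
boundary of the cylinder $B^n\times[-1,1]$. So the family extends continuously
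to the closed cylinder, with boundary values
$E_{a,s}=\{s+\langle a,\xi\rangle>0\}$. These have relative perimeter at most
$|D^k|$, and antipodal boundary parameters give complementary sets. The relative
boundaries therefore define a map $\Phi$ on $\mathbb{RP}^{n+1}$ with
$\mathbf M(\Phi)\le|\Sigma|$. The class $\Phi^*\bar\lambda$ is the generator, so
$\Phi^*\bar\lambda^{n+1}\ne0$.

\emph{No concentration of mass.} Suppose that $(a_i,s_i)\to(a,s)$ and that
$\Phi(a_i,s_i)$ has mass at least $\epsilon>0$ in a ball whose radius tends to
zero. Flat disks do not concentrate, so we may assume that the parameters are
interior. By \eqref{area}, $|s|<1$. Let $\Omega_i\subset\Sigma$ be the set of
nearest points that correspond to the small ball, and put
\[
f_i=(I-a_i\otimes a_i)^{1/2}(x+\beta_i\nu).
\]
The metric of the $i$-th hyperplane is $|(I-a_i\otimes a_i)^{1/2}dy|^2$. So
$f_i$ has Jacobian $|\det(I-\beta_iS)|$, and the diameter of $f_i(\Omega_i)$
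tends to zero. These sets are bounded by \eqref{slab}, so a subsequence shrinks
to a point $p$. The set $\{\langle a,\nu\rangle=1\}$ has measure zero, because
$\nu$ is analytic and not constant. Off this set, $f_i$ converges locally
smoothly to a map $f$. The Jacobians are at most $1$ on $\Omega_i$, so the
reverse Fatou lemma gives
\[
\epsilon\le\limsup_{i\to\infty}\int_{\Omega_i}\operatorname{Jac}f_i
\le\int_{f^{-1}(p)}\operatorname{Jac}f=0.
\]
This is a contradiction. Hence $\Phi$ is an $(n+1)$-sweepout.
\end{proof}

\begin{proof}[Proof of Proposition \ref{index}]
The index form is
\[
Q(v)=\int_\Sigma\big(|\nabla v|^2-|A|^2v^2\big)-\int_{\partial\Sigma}v^2.
\]
By Kusner and McGrath \cite[Corollary 4.2]{KM}, $\Sigma$ is a radial graph: for
a suitable unit normal $\nu$, the Jacobi field $\zeta=\langle x,\nu\rangle$ is
positive in the interior. It vanishes on $\partial\Sigma$, so
$\kappa:=-\partial_\eta\zeta>0$ by Hopf's lemma. If $e$ is the unit tangent of
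$\partial\Sigma$, then
\[
\partial_\eta\nu=-\kappa x,\qquad\nu'=\kappa e,\qquad e'=-x-\kappa\nu.
\]
Thus each boundary component $\Gamma_i$ is a strictly convex curve in $\Sp^2$,
and $\nu$ maps it diffeomorphically onto its polar curve. The polar curve has
line element $\kappa\,ds$ and geodesic curvature $1/\kappa$. It bounds a strictly
convex disk $\Delta_i\subset\Sp^2$ with inward conormal $-x$.

Since $\partial_\eta\nu$ points into $\Delta_i$, attaching these disks to
$\Sigma$ produces a sphere $\widehat\Sigma$, and the Gauss map extends to a
branched cover $\widehat\Sigma\to\Sp^2$. Give $\widehat\Sigma$ the pulled back
metric. By Gauss--Bonnet, $\Delta_i$ has area $2\pi-|\Gamma_i|$, and $\Sigma$ has
area $|\partial\Sigma|+2\pi(b-2)$ in this metric. So the cover has degree
$d=b-1$. By conformal invariance of the Dirichlet integral,
\begin{equation}\label{split}
\int_{\widehat\Sigma}\big(|\nabla v|^2-2v^2\big)
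=Q(v)+\int_{\partial\Sigma}v^2\,ds+\sum_i\int_{\Delta_i}\big(|\nabla v|^2-2v^2\big).
\end{equation}

For a generic rational map of degree $d$, the Laplacian of the pulled back
metric has exactly $2d-1$ eigenvalues below $2$ \cite{EK,MR}. The coordinate
functions give three more, equal to $2$. By continuity of eigenvalues, every
rational map of degree $d$ has at least $2d+2$ eigenvalues in $[0,2]$. Let $V$
be the span of the corresponding eigenfunctions on $\widehat\Sigma$. Then
$\dim V\ge2b$, so
\[
V_0=\Big\{v\in V:\int_{\Gamma_i}\kappa v\,ds=0\text{ for all }i\Big\}
\]
has dimension at least $b$.

We claim that $\int_{\Delta_i}(|\nabla v|^2-2v^2)>0$ whenever $v\not\equiv0$ on
$\Delta_i$ and $v$ has mean zero on $\partial\Delta_i$. Let $w$ minimize the
Rayleigh quotient under this constraint, with minimum $\mu\ge0$. Then
$\Delta w=-\mu w$, the normal derivative $w_n$ is constant, and
$\int|\nabla w|^2=\mu\int w^2$. Write $w'$ for the tangential derivative.
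Reilly's formula and $|\nabla^2w|^2\ge\frac12(\Delta w)^2$ give
\[
\Big(\frac{\mu^2}2-\mu\Big)\int_{\Delta_i}w^2
\ge\int_{\partial\Delta_i}\frac{w_n^2+(w')^2}{\kappa}.
\]
The right hand side is positive, since otherwise $w=w_n=0$ on
$\partial\Delta_i$ and $w\equiv0$. So $\mu>2$, as claimed.

A nonzero $v\in V_0$ is real analytic, so it does not vanish identically on any
$\Delta_i$. The left hand side of \eqref{split} is nonpositive on $V$. Therefore
$Q$ is negative definite on $V_0$.

Finally, $Q(\zeta,v)=-\int_{\partial\Sigma}\kappa v\,ds$ for every $v$. Hence
$Q(\zeta)=0$, the function $\zeta$ is $Q$-orthogonal to $V_0$, and
$Q(\zeta,1)<0$. Choose $v_0\in V_0$ so that $f=1-v_0$ is $Q$-orthogonal to
$V_0$. For small $\epsilon>0$, the function $\zeta+\epsilon f$ is $Q$-orthogonal
to $V_0$ and $Q(\zeta+\epsilon f)<0$. The index is therefore at least $b+1$.
\end{proof}

\begin{thebibliography}{99}

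\bibitem{ACS} L. Ambrozio, A. Carlotto and B. Sharp, \emph{Index estimates for
free boundary minimal hypersurfaces}, Math. Ann. 370 (2018).

\bibitem{BPG} E. Barbosa, E. Pereira and R. Gon\c{c}alves, \emph{Uniqueness
results for free boundary minimal hypersurfaces in conformally Euclidean balls
and annular domains}, J. Geom. Anal. 31 (2021).

\bibitem{BV} E. Barbosa and C. Viana, \emph{Area rigidity for the equatorial
disk in the ball}, arXiv:1807.07408.

\bibitem{BS} J. Bokowski and E. Sperner, \emph{Zerlegung konvexer K\"orper durch
minimale Trennfl\"achen}, J. Reine Angew. Math. 311/312 (1979).

\bibitem{B} S. Brendle, \emph{A sharp bound for the area of minimal surfaces in
the unit ball}, Geom. Funct. Anal. 22 (2012).

\bibitem{CLY} S.-Y. Cheng, P. Li and S.-T. Yau, \emph{Heat equations on minimal
submanifolds and their applications}, Amer. J. Math. 106 (1984).

\bibitem{D} B. Devyver, \emph{Index of the critical catenoid}, Geom. Dedicata
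199 (2019).

\bibitem{EK} N. Ejiri and M. Kotani, \emph{Index and flat ends of minimal
surfaces}, Tokyo J. Math. 16 (1993).

\bibitem{EWW} T. Ekholm, B. White and D. Wienholtz, \emph{Embeddedness of
minimal surfaces with total boundary curvature at most $4\pi$}, Ann. of Math.
155 (2002).

\bibitem{FS} A. Fraser and R. Schoen, \emph{The first Steklov eigenvalue,
conformal geometry, and minimal surfaces}, Adv. Math. 226 (2011).

\bibitem{GL} J. Ge and F. Li, \emph{Volume gap for minimal submanifolds in
spheres, II}, arXiv:2608.21144.

\bibitem{GLWZ} Q. Guang, M. Li, Z. Wang and X. Zhou, \emph{Min-max theory for
free boundary minimal hypersurfaces II: general Morse index bounds and
applications}, Math. Ann. 379 (2021).

\bibitem{H} G. Huisken, \emph{Asymptotic behavior for singularities of the mean
curvature flow}, J. Differential Geom. 31 (1990).

\bibitem{K} D. Ketover, \emph{Free boundary minimal surfaces of unbounded
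genus}, arXiv:1612.08691.

\bibitem{KS} D. Ko and G. Shao, \emph{Free boundary minimal annuli in convex
balls}, arXiv:2608.14679.

\bibitem{KM} R. Kusner and P. McGrath, \emph{On Steklov eigenspaces for free
boundary minimal surfaces in the unit ball}, Amer. J. Math. 146 (2024).

\bibitem{LL} A.-M. Li and J.-M. Li, \emph{An intrinsic rigidity theorem for
minimal submanifolds in a sphere}, Arch. Math. 58 (1992).

\bibitem{Li} M. Li, \emph{Free boundary minimal surfaces in the unit ball:
recent advances and open questions}, arXiv:1907.05053.

\bibitem{MN} F. C. Marques and A. Neves, \emph{Min-max theory and the Willmore
conjecture}, Ann. of Math. 179 (2014).

\bibitem{MR} S. Montiel and A. Ros, \emph{Schr\"odinger operators associated to
a holomorphic map}, Lecture Notes in Math. 1481, Springer, 1991.

\bibitem{N} J. C. C. Nitsche, \emph{Stationary partitioning of convex bodies},
Arch. Rational Mech. Anal. 89 (1985).

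\bibitem{O} OpenAI, \emph{The Solomon--Yau least-volume theorem}, preprint,
September 2026, \texttt{github.com/openai/math}.

\bibitem{Sa} P. Sargent, \emph{Index bounds for free boundary minimal surfaces
of convex bodies}, Proc. Amer. Math. Soc. 145 (2017).

\bibitem{SSTZ} G. Smith, A. Stern, H. Tran and D. Zhou, \emph{On the Morse index
of higher-dimensional free boundary minimal catenoids}, Calc. Var. Partial
Differential Equations 60 (2021).

\bibitem{T} H. Tran, \emph{Index characterization for free boundary minimal
surfaces}, Comm. Anal. Geom. 28 (2020).

\bibitem{WX} P. Wang and Z. Xie, \emph{Area gaps for minimal surfaces in
spheres}, arXiv:2610.28317.

\bibitem{W} B. White, \emph{A local regularity theorem for mean curvature flow},
Ann. of Math. 161 (2005).

\end{thebibliography}

\end{document}
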